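\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\oO}{\overline{\Omega}}
\newcommand{\oB}{\overline{B}}
\newcommand{\dd}{\mathrm{\,d}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Comparison principle for the $\infty$-eigenvalue problem]{On the comparison principle for the $\infty$-eigenvalue problem in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a comparison principle for viscosity sub- and supersolutions of $\max\{\Lambda w-|\nabla w|,\Delta_\infty w\}=0$ at the principal eigenvalue $\Lambda$. It holds in every bounded convex domain, in any dimension. Hence the $\infty$-ground state of a convex domain is unique up to a factor, which settles the problem left open by Hynd, Smart, and Yu, and the first eigenfunctions of the $p$-Laplacian converge as $p\to\infty$. Without convexity, uniqueness can fail even when there is only one largest inscribed ball, and the eigenfunctions need not converge.
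\end{abstract}

\maketitle

\section{Introduction}

The uniqueness theory for viscosity solutions, as presented in \cite{CIL92}, needs some room: one of the two functions being compared has to be perturbed into a strict sub- or supersolution. For equations $F(\cH w,x)=0$, where $\cH w$ is the Hessian matrix, Brustad \cite{Bru20} has shown how little room is enough, and for $F(\cH w)=0$ his condition is also necessary. He asks about operators that depend on $\nabla w$ and $w$ as well, and proposes the $p$-Laplacian as a test case.

General results for such operators, like \cite{BB01} and \cite{CHLP20}, assume monotonicity in $w$. They do not apply to eigenvalue problems, where the dependence on $w$ has the wrong sign. For the $p$-Laplacian, the variational structure is a substitute. In a bounded domain $\Omega\subseteq\mR^n$, the minimum
\begin{equation}\label{eq:rayleigh}
\lambda_p:=\min_{0\neq w\in W^{1,p}_0(\Omega)}\frac{\int_\Omega|\nabla w|^p\dd x}{\int_\Omega|w|^p\dd x}
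\end{equation}
is attained by exactly one positive function $w_p$ with $\max w_p=1$ (\cite{Lin90}). This paper is about the case $p=\infty$, where that substitute is no longer available.

Let $d$ be the distance to the complement of $\Omega$. The \emph{inradius} and the \emph{high ridge} of $\Omega$ are
\[R:=\max d\qquad\text{and}\qquad M:=\{x\in\Omega\;|\;d(x)=R\}.\]
Juutinen, Lindqvist, and Manfredi \cite{JLM99} (see also \cite{FIN99}) proved that $\lambda_p^{1/p}\to1/R$. They also proved that every sequence $p\to\infty$ has a subsequence along which $w_p$ converges uniformly to a positive viscosity solution of
\begin{equation}\label{eq:main}
\max\Big\{\frac wR-|\nabla w|,\;\Delta_\infty w\Big\}=0.
\end{equation}
Here $\Delta_\infty w=\langle\cH w\,\nabla w,\nabla w\rangle$ is the $\infty$-Laplacian.

\begin{defin}[Ground state]
\end{defin}
\vspace{-\baselineskip}
A \emph{ground state} of $\Omega$ is a positive viscosity solution $w\in C(\oO)$ of \eqref{eq:main} with $w|_{\partial\Omega}=0$. It is \emph{variational} if it is a multiple of a subsequential limit of $w_p$.

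\medskip

This leaves two basic questions. Is the ground state unique up to a factor? And does $w_p$ converge without passing to a subsequence? The comparison principle in \cite{JLM99} says that the quotient of two ground states has no larger values inside a compactly contained subdomain than on its boundary. That does not give uniqueness, since both functions vanish on $\partial\Omega$. Yu \cite{Yu07} proved uniqueness in a class of domains, containing balls and stadiums, where $d$ itself is the ground state. Hynd, Smart, and Yu \cite{HSY13} then found a dumbbell with several ground states, and posed the convex case as a problem. As far as we know, it has been open even for a square. The finer results on convex domains in \cite{CF19} and \cite{LL23} are accordingly about variational ground states.

We solve this problem. Recall that $\Omega$ is \emph{star-shaped with respect to a ball} $B\subseteq\Omega$ if it contains every segment from a point of $B$ to a point of $\Omega$.

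\begin{theorem}\label{thm}
Let $\Omega\subseteq\mR^n$ be a bounded convex domain or, more generally, a bounded domain that is star-shaped with respect to a ball of radius $R$. Let $u\in USC(\oO)$ be a subsolution of \eqref{eq:main} with $u|_{\partial\Omega}\leq0$, and let $v\in LSC(\Omega)$ be a positive supersolution. Then $v$ is constant on $M$, and
\[u\leq v\quad\text{on $M$}\qquad\text{implies}\qquad u\leq v\quad\text{in $\Omega$.}\]
\end{theorem}

\begin{corollary}\label{cor}
Such a domain has exactly one ground state $w_\infty$ with $\max w_\infty=1$, and $w_p\to w_\infty$ uniformly in $\oO$ as $p\to\infty$.
\end{corollary}

No smoothness or strict convexity of $\partial\Omega$ is assumed. The dumbbell in \cite{HSY13} has a disconnected high ridge, and one might suspect that this is the only obstruction to uniqueness. It is not. Moreover, the second question also has a negative answer in general.

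\begin{theorem}\label{thm:counter}
\begin{enumerate}[(a)]
\item There is a bounded domain in $\mR^2$ whose high ridge is a single point, and which has two ground states that are not proportional.
\item There is a bounded simply connected domain in $\mR^2$ in which $w_p$ does not converge as $p\to\infty$.
\end{enumerate}
\end{theorem}

The proof of Theorem \ref{thm} makes no attempt to produce a strict sub- or supersolution. It deforms the equation instead. Place the origin at the center of the ball, let $0<\rho<R$, and put $\ell:=R-\rho$. The dilation $u_\rho(y)=\frac\ell Ru(\frac R\ell y)$ of $u$, and the minimum $T_\rho v$ of $v$ over balls of radius $\rho$, both belong to the eigenvalue problem with $\ell$ in place of $R$. We study
\[\Theta(\rho):=\sup\frac{u_\rho}{T_\rho v}\]
in three steps.
\begin{enumerate}[1)]
\item The supremum is attained at a point $y$ from which both functions descend linearly, along one straight segment, until they vanish.
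\item By the geometry of $\Omega$, this segment is orthogonal to $y$.
\item Because of the orthogonality, a change of $\rho$ costs only a second order error. Thus $\Theta$ is nondecreasing.
\end{enumerate}
As $\rho\to0$, the function $\Theta$ controls the quotient $u/v$ in all of $\Omega$. As $\rho\to R$, it only sees $\max u$ and the value of $v$ at the origin.

The convexity properties in Section \ref{sec:balls} are versions of the comparison with cones of Crandall, Evans, and Gariepy \cite{CEG01}. In step 1), the idea of passing to maxima and minima over balls and then selecting an extremal contact point comes from Le Gruyer \cite{LeG07} and from the proof by Armstrong and Smart \cite{AS10} of Jensen's uniqueness theorem \cite{Jen93}. The straight segment and the monotonicity of $\Theta$ are, to our knowledge, new.

Section \ref{sec:appl} contains consequences of Theorem \ref{thm}. Step 1) is carried out in Section \ref{sec:contact}, and steps 2) and 3) in Section \ref{sec:proof}. Theorem \ref{thm:counter} is proved in Section \ref{sec:counter}.

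\subsection{Definitions and notation}

A domain is an open and connected set. An upper semicontinuous $u$ is a \emph{subsolution} of \eqref{eq:main} if
\begin{equation}\label{eq:sub}
|\nabla\phi(x)|\leq u(x)/R\qquad\text{or}\qquad\Delta_\infty\phi(x)\geq0
\end{equation}
whenever $\phi\in C^2$ and $u-\phi$ has a local maximum at $x$. A lower semicontinuous $v$ is a \emph{supersolution} if
\begin{equation}\label{eq:super}
|\nabla\phi(x)|\geq v(x)/R\qquad\text{and}\qquad\Delta_\infty\phi(x)\leq0
\end{equation}
whenever $v-\phi$ has a local minimum at $x$. All functions are real valued. Both classes are closed under multiplication by positive constants.

For $\ell>0$, an \emph{$\ell$-subsolution} is an upper semicontinuous function $u\colon\mR^n\to[0,\infty)$ with compact support that satisfies \eqref{eq:sub}, with $\ell$ in place of $R$, at the points where it is positive. If $u$ is as in Theorem \ref{thm}, then $\max\{u,0\}$, extended by zero, is an $R$-subsolution. So is the cone
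\[C_z(x):=\max\{R-|x-z|,0\}\]
for every $z\in\mR^n$. Finally, $B_r(c)$ is the open ball, and
\[T^ru(c):=\max_{\oB_r(c)}u,\qquad T_rv(c):=\min_{\oB_r(c)}v.\]
When $v$ is defined only in $\Omega$, it is understood that $r<d(c)$.

\section{Some applications}\label{sec:appl}

\begin{proof}[Proof of Corollary \ref{cor}]
A ground state attains its maximum on $M$, by \eqref{eq:lip} below, and it is constant there by Theorem \ref{thm}. Two ground states with maximum 1 therefore agree on $M$, and the Theorem applies in both directions. Existence and convergence now follow from the compactness result in \cite{JLM99} quoted above.
\end{proof}

In particular, every ground state of such a domain is variational, and it has all the symmetries of the domain. The Theorem also says that $w_\infty$ is the largest subsolution with nonpositive boundary values and maximum 1, and the smallest positive supersolution that equals 1 on $M$.

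\begin{proposition}[Convex domains]
In the class of bounded convex domains, the normalized ground state, extended by zero, has the following properties.
\begin{enumerate}[(i)]
\item It increases with the domain as long as the inradius is unchanged.
\item It depends continuously on the domain, with respect to the Hausdorff distance and uniform convergence.
\item Its logarithm is concave in the domain.
\end{enumerate}
\end{proposition}

\begin{proof}
(i): If $\Omega\subseteq\Omega'$ have the same inradius, the ground state of $\Omega'$ is a positive supersolution in $\Omega$ that equals 1 on $M$.

(ii): Let $\Omega_j\to\Omega$. Then $R_j\to R$, and $d_j\to d$ uniformly. By Lemma \ref{lem:sub}, the ground states are $1/R_j$-Lipschitz and bounded by $d_j/R_j$. A subsequential limit has maximum 1, vanishes outside $\Omega$, and solves \eqref{eq:main} by the stability of viscosity solutions. It is positive by Lemma \ref{lem:super}, so it is the ground state of $\Omega$.

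(iii): In a smooth convex domain, $\log w_p$ is concave by Sakaguchi's theorem \cite{Sak87}. Use Corollary \ref{cor} and then (ii).
\end{proof}

\begin{example}
Let $\Omega$ be a bounded union of convex domains that all contain $B_1(0)$ and all lie in the slab $|x_n|<1$. Then $R=1$, and $\Omega$ is star-shaped with respect to $B_1(0)$. The ground state is thus unique, although $\Omega$ is in general not convex.
\end{example}

\section{The functions $T^ru$ and $T_rv$}\label{sec:balls}

For an $\infty$-subharmonic function, $r\mapsto T^ru(c)$ is convex. For our subsolutions, a secant of slope $\sigma$ can be continued only up to the height $\sigma\ell$.

\begin{lemma}\label{lem:sub}
Let $u$ be an $\ell$-subsolution, let $c\in\mR^n$ and $\alpha>0$, and put $\sigma:=(T^\alpha u(c)-u(c))/\alpha$. Then
\[T^ru(c)\geq\min\{u(c)+\sigma r,\;\sigma\ell\}\qquad\text{for all $r>\alpha$.}\]
In particular, $u$ is Lipschitz with constant $(\max u)/\ell$.
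\end{lemma}

\begin{proof}
Suppose the inequality fails for some $r$. Choose $\sigma'<\sigma$ close to $\sigma$, and then $\eta>0$ small, so that $\phi(s):=u(c)+\sigma's-\eta s^2$ satisfies
\[\phi(r)>T^ru(c)\qquad\text{and}\qquad\ell\phi'>T^ru(c)\quad\text{on $[0,r]$.}\]
The function $u(z)-\phi(|z-c|)$ is zero at $c$ and negative on $\partial B_r(c)$. It is positive somewhere in $\oB_\alpha(c)$, because $\phi$ is increasing and $\phi(\alpha)<T^\alpha u(c)$. It therefore has a positive maximum at a point of $B_r(c)\setminus\{c\}$. There $u>0$, the gradient of the test function has length $\phi'>u/\ell$, and its $\infty$-Laplacian is $(\phi')^2\phi''<0$. This is a contradiction.

Letting $r\to\infty$ gives $\sigma\ell\leq\max u$, which is the Lipschitz bound.
\end{proof}

It follows that an $R$-subsolution vanishing outside $\Omega$ satisfies
\begin{equation}\label{eq:lip}
u\leq(\max u)\,d/R.
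\end{equation}
Unless $u\equiv0$, all its maximum points lie in $M$.

\begin{lemma}\label{lem:super}
Let $v\geq0$ be a supersolution of \eqref{eq:main} in $\Omega$, and let $c\in\Omega$.
\begin{enumerate}[(1)]
\item The function $r\mapsto T_rv(c)$ is concave on $[0,d(c))$. Moreover, $v$ is continuous. Either $v\equiv0$, or $v>0$ and the local Lipschitz constant of $\log v$ at $c$ is at most $1/d(c)$.
\item The \emph{slope}
\[S(c):=\lim_{r\to0^+}\frac{v(c)-T_rv(c)}{r}\]
is upper semicontinuous, and $T_rv(c)\leq v(c)-rS(c)$.
\item $\displaystyle S(c)\geq\limsup_{z\to c}\frac{v(z)-v(c)}{|z-c|}$.
\item $S(c)\geq v(c)/R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): The function $g(r):=T_rv(c)$ is nonincreasing. Suppose that $g(r_2)$ lies below the chord over $[r_1,r_3]$, where $r_1<r_2<r_3$. This chord has negative slope. Bending it slightly, we get a function $\phi$ with $\phi'<0<\phi''$ that agrees with $g$ at $r_1$ and $r_3$, and has $\phi(r_2)>g(r_2)$. Then $v(z)-\phi(|z-c|)$ has a negative minimum in $r_1<|z-c|<r_3$, contrary to the second inequality in \eqref{eq:super}.

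Since $g$ is concave and nonnegative,
\[v(z)\geq v(c)\Big(1-\frac{|z-c|}{d(c)}\Big)\qquad\text{for $|z-c|<d(c)$.}\]
The remaining claims follow by also interchanging $z$ and $c$.

(2): By (1), the quotient is nondecreasing in $r$. Thus $S$ is an infimum of continuous functions.

(3): Let $z_j\to c$ with $v(z_j)-v(c)\geq\sigma|z_j-c|$. The quotient $(v(z_j)-T_rv(z_j))/r$ is at least $\sigma$ for $r=|z_j-c|$, and hence for all larger $r$. Let $j\to\infty$ and then $r\to0$.

(4): If $\sigma>S(c)$, then $v(z)+\sigma|z-c|$ has a strict local minimum at $c$. So $v(z)+\sigma\sqrt{|z-c|^2+\eta^2}$ has local minima at points $z_\eta\to c$ as $\eta\to0$. The first inequality in \eqref{eq:super} gives $v(z_\eta)/R\leq\sigma$.
\end{proof}

\section{The contact set of $u$ and $T_\rho v$}\label{sec:contact}

In this Section the shape of $\Omega$ plays no role. We fix $0<\rho<R$ and $\ell:=R-\rho$, a positive supersolution $v$ of \eqref{eq:main} in $\Omega$, and an $\ell$-subsolution $u\not\equiv0$ such that
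\[d>\rho\qquad\text{on}\qquad D:=\{u>0\}.\]
Note that $D$ is open, and that $\overline D$ is a compact subset of $\Omega$.

\begin{proposition}[The straight segment]\label{prop:segment}
The supremum of $u/T_\rho v$ over $D$ is finite. It is attained at a point $y\in D$ for which there is a unit vector $e$ such that
\begin{enumerate}[(i)]
\item $T_\rho v(y)=\frac\ell Rv(y)$,
\item $v(y-te)=\frac{R-t}{R}v(y)$ for $\rho\leq t<R$,
\item $y-\ell e\in\overline D$ and $y-Re\notin\Omega$.
\end{enumerate}
\end{proposition}

We first set up the situation in which the proof takes place. Suppose that, for a constant $m\geq0$,
\begin{equation}\label{eq:order}
u(y)\leq v(x)+m\qquad\text{whenever $y\in D$ and $|x-y|\leq\rho$.}
\end{equation}
We call $(y,x)$ a \emph{contact pair} if equality holds, and we call $u(y)$ its \emph{height}. For each $\eta>0$, the contact pairs of height at least $\eta$ form a compact set.

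Let $(y,x)$ be a contact pair. Then $v(x)=T_\rho v(y)$. By Lemma \ref{lem:super}, the function $r\mapsto T_rv(y)$ is strictly decreasing, so
\[x=y-\rho e\qquad\text{for a unit vector $e$.}\]
By concavity, $v(x+te)\geq T_{\rho-t}v(y)\geq v(x)+t(v(y)-v(x))/\rho$ for $0\leq t\leq\rho$. Also, $v(x)\leq v(y)(1-\rho/R)$ by parts (2) and (4) of the Lemma. With part (3), we get
\begin{equation}\label{eq:slope}
S(x)\geq\frac{v(y)-v(x)}{\rho}\geq\frac{v(y)}R\geq\frac{v(x)}\ell.
\end{equation}

A \emph{step} of the pair is a number $\alpha\in(0,\rho)$ such that $c:=y-\alpha e$ lies in $D$. All small $\alpha>0$ are steps. Since $\oB_\alpha(x)\subseteq\oB_\rho(c)$,
\begin{equation}\label{eq:chain}
u(c)\leq T_\rho v(c)+m\leq T_\alpha v(x)+m\leq u(y)-\alpha S(x).
\end{equation}
In particular,
\begin{equation}\label{eq:sigma}
\sigma_\alpha:=\frac{u(y)-u(c)}{\alpha}\geq S(x).
\end{equation}

\begin{lemma}[Ascent]\label{lem:ascent}
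If a step of the contact pair $(y,x)$ has $\sigma_\alpha\ell>u(y)$, then there is a contact pair $(y',x')$ with $u(y')>u(y)$ and $S(x')\geq\sigma_\alpha$.
\end{lemma}

\begin{proof}
For $0\leq r\leq\rho$, put
\[f(r):=T^ru(c),\qquad g(r):=T_{\rho-r}v(c)+m,\qquad L(r):=u(c)+\sigma_\alpha r.\]
Then $f\leq g$ by \eqref{eq:order} and the triangle inequality. Since $|y-c|=\alpha$ and $|x-c|=\rho-\alpha$, we have
\[f(\alpha)=g(\alpha)=u(y)=L(\alpha).\]
Choose $r_0\in(\alpha,\rho)$ with $L(r_0)\leq\sigma_\alpha\ell$. Lemma \ref{lem:sub} gives $g\geq f\geq L$ on $[\alpha,r_0]$. Moreover, $g(0)\geq u(c)=L(0)$. The concave function $g-L$ is thus nonnegative at both ends of $[0,r_0]$ and zero at an interior point, so it vanishes identically. Hence $f=g=L$ on $[\alpha,r_0]$.

Fix $r\in(\alpha,r_0)$. Take $y'\in\oB_r(c)$ with $u(y')=f(r)$, and $x'\in\oB_{\rho-r}(c)$ with $v(x')+m=g(r)$. This is a contact pair of height $L(r)>u(y)$, and $|x'-c|=\rho-r$. If $z$ lies on the segment from $x'$ to $c$ and $t:=|z-x'|\leq r_0-r$, then
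\[v(z)\geq g(r+t)-m=v(x')+\sigma_\alpha t.\]
Therefore $S(x')\geq\sigma_\alpha$ by Lemma \ref{lem:super} (3).
\end{proof}

\begin{proof}[Proof of the Proposition]
\emph{The supremum is attained.} Denote it by $\theta\in(0,\infty]$, and let $0<\tau<\theta$. The number $m:=\sup_D(u-\tau T_\rho v)$ is positive. It is attained, because $u$ vanishes on $\partial D$. So \eqref{eq:order} holds for the supersolution $\tau v$, and there is a highest contact pair $(y_\tau,x_\tau)$. By Lemma \ref{lem:ascent}, \eqref{eq:sigma}, and \eqref{eq:slope},
\[u(y_\tau)\geq\ell\sigma_\alpha\geq\tau\,\frac\ell R\,\min_{\overline D}v.\]
It follows that $\theta<\infty$, and that $y_\tau$ stays in a compact subset of $D$ as $\tau\to\theta$. Since $u(y_\tau)>\tau T_\rho v(y_\tau)$, the supremum is attained at a limit point.

After multiplying $v$ by $\theta$, we may assume that \eqref{eq:order} holds with $m=0$ and that contact pairs exist. Let $h$ be the largest height of a contact pair, and put
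\[a:=h/\ell.\]

\emph{Every step of every contact pair has $\sigma_\alpha\leq a$.} Suppose that some step has $\sigma:=\sigma_\alpha>a$. Then $\sigma\ell>h$, and Lemma \ref{lem:ascent} gives a contact pair $(y,x)$ with $S(x)\geq\sigma$. Since $S$ is upper semicontinuous, there is a highest pair with this property. By \eqref{eq:sigma}, Lemma \ref{lem:ascent} applies to that pair too, and it produces a higher one with the same property. This is a contradiction.

\emph{Contact pairs with $S(x)\geq a$ slide along their own direction.} Let $(y,x)$ be such a pair, with $x=y-\rho e$, and let $\alpha$ be a step. Then $a\geq\sigma_\alpha\geq S(x)\geq a$, so we have equality throughout \eqref{eq:chain}:
\[u(c)=T_\alpha v(x)=u(y)-a\alpha.\]
Take $x'\in\oB_\alpha(x)$ with $v(x')=T_\alpha v(x)$. Then $(c,x')$ is a contact pair, and hence $|x'-c|=\rho$. But the only point of $\oB_\alpha(x)$ at distance $\rho$ from $c$ is $x-\alpha e$. We have shown that $(y-\alpha e,x-\alpha e)$ is a contact pair of height $u(y)-a\alpha$ for all small $\alpha>0$.

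\emph{Conclusion.} Let now $(y,x)$ be a contact pair of height $h$, with $x=y-\rho e$. The last term in \eqref{eq:slope} equals $a$, while the first is at most $\sigma_\alpha\leq a$. So all the terms are equal to $a$. In particular $v(y)=aR$ and $T_\rho v(y)=a\ell$, which is (i).

We claim that $(y-se,x-se)$ is a contact pair of height $h-as$ for all $0\leq s<\ell$. This is true for small $s$. If it is true on $[0,s_0)$ with $0<s_0<\ell$, it is true at $s_0$ by continuity, because $h-as_0>0$. Moreover, $S(x-s_0e)\geq a$ by Lemma \ref{lem:super} (3), and the pair slides on. This proves the claim.

Putting $t=\rho+s$ gives (ii). As $s\to\ell$ we get $y-\ell e\in\overline D$ and $v(x-se)\to0$. Since $v$ is positive and continuous in $\Omega$, the point $x-\ell e=y-Re$ is not in $\Omega$.
\end{proof}

\section{Proof of the Theorem}\label{sec:proof}

Assume that $\Omega$ is star-shaped with respect to $B:=B_R(0)$. We shall use that $\lambda z+(1-\lambda)b\in\Omega$ for $0<\lambda<1$ whenever
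\begin{equation}\label{eq:star}
z\in\Omega,\ b\in\oB\qquad\text{or}\qquad z\in\oO,\ b\in B.
\end{equation}
Indeed, one can move the point that lies in a closure slightly into the open set, and compensate with the other point.

\begin{proposition}\label{prop:center}
If $u$ is an $R$-subsolution vanishing outside $\Omega$, and $v$ is a positive supersolution in $\Omega$, then
\[u\leq\frac{\max u}{v(0)}\,v\qquad\text{in $\Omega$.}\]
\end{proposition}

\begin{proof}
We may assume $u\not\equiv0$. For $0<\rho<R$ and $\ell:=R-\rho$, the function
\[u_\rho(y):=\frac\ell R\,u\Big(\frac R\ell y\Big)\]
is an $\ell$-subsolution. It is positive only in $\frac\ell R\Omega$, and $d>\rho$ in this set by the first case of \eqref{eq:star}. Proposition \ref{prop:segment} therefore applies to $u_\rho$ and $v$. Let
\[\Theta(\rho):=\max_{\{u_\rho>0\}}\frac{u_\rho}{T_\rho v},\]
and let $y=y(\rho)$ and $e=e(\rho)$ be as in that Proposition. By (i),
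\begin{equation}\label{eq:Theta}
\Theta(\rho)=\frac{u(Ry/\ell)}{v(y)}.
\end{equation}
Also, $|y|\leq K\ell$, where $K:=\sup_{x\in\Omega}|x|/R$.

\emph{The vectors $y$ and $e$ are orthogonal.} Consider the line $z(s):=-Re+sy$. By (iii),
\[z(1)\notin\Omega\qquad\text{and}\qquad z(R/\ell)=\frac R\ell(y-\ell e)\in\oO.\]
If $\langle y,e\rangle\neq0$, the line crosses $\partial B$ transversally at $s=0$, so $z(s)\in B$ for some $s<1$. Then $z(1)$ lies strictly between a point of $B$ and a point of $\oO$. This contradicts the second case of \eqref{eq:star}.

\emph{The function $\Theta$ is nondecreasing.} Let $\rho':=\rho+\delta<R$, where $0<\delta\leq2\rho/K^2$, and put $\ell':=R-\rho'$. The point $y':=\frac{\ell'}{\ell}y$ satisfies
\[u_{\rho'}(y')=\frac{\ell'}R\,u(Ry/\ell)>0,\qquad|y'-y|\leq K\delta,\qquad\langle y'-y,e\rangle=0.\]
Set $t:=\sqrt{\rho'^2-|y'-y|^2}$. Then
\[\rho\leq t\leq\rho'\qquad\text{and}\qquad\rho'-t\leq K^2\delta^2/\rho'.\]
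By the orthogonality, $y-te$ is at distance $\rho'$ from $y'$. So (ii) gives
\[T_{\rho'}v(y')\leq v(y-te)=\frac{R-t}{R}\,v(y)\leq\frac{\ell'}R\Big(1+\frac{K^2\delta^2}{\rho'\ell'}\Big)v(y).\]
Together with \eqref{eq:Theta}, this yields
\[\Theta(\rho)\leq\Big(1+\frac{K^2\delta^2}{\rho'\ell'}\Big)\,\Theta(\rho+\delta).\]
Given $0<\rho_1<\rho_2<R$, divide $[\rho_1,\rho_2]$ into $N$ equal parts. For large $N$ we get $\Theta(\rho_1)\leq(1+C/N^2)^N\Theta(\rho_2)$, with $C$ independent of $N$. Thus $\Theta(\rho_1)\leq\Theta(\rho_2)$.

As $\rho\to R$ we have $y(\rho)\to0$. By \eqref{eq:Theta} and the monotonicity,
\[\Theta(\rho)\leq\frac{\max u}{v(0)}\qquad\text{for all $0<\rho<R$.}\]
Since $T_\rho v\leq v$, this implies
\[\frac\ell R\,u(x)\leq\frac{\max u}{v(0)}\,v\Big(\frac\ell Rx\Big),\qquad x\in\Omega.\]
It remains to let $\rho\to0$.
\end{proof}

Let now $u$ and $v$ be as in Theorem \ref{thm}, and let $z\in M$. The convex hull $\Omega'$ of $B\cup B_R(z)$ is contained in $\Omega$. It has inradius $R$, and it is star-shaped with respect to both balls. Proposition \ref{prop:center}, applied in $\Omega'$ to the cone $C_z$ and evaluated at $z$, gives $v(0)\leq v(z)$. Interchanging the roles of $0$ and $z$ gives the opposite inequality. Hence $v\equiv v(0)$ on $M$.

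Finally, suppose that $u\leq v$ on $M$. We may replace $u$ by its positive part, extended by zero. By \eqref{eq:lip}, its maximum is attained on $M$, so $\max u\leq v(0)$. Proposition \ref{prop:center} then gives $u\leq v$ in $\Omega$, and the Theorem is proved. \qed

\section{Two domains where the conclusions fail}\label{sec:counter}

Both domains are dumbbells in the plane, as in \cite{HSY13}, and both have inradius $R=1$. We write $e_1:=(1,0)$.

\subsection{One largest disc and two ground states}

Let $\delta:=10^{-6}$, $P:=-e_1$, $Q:=(1-\delta)e_1$, and
\[\Omega:=\big(B_1(P)\cup B_1(Q)\big)\setminus\{0\}.\]
The union of the two discs contains no other disc of radius at least 1. The origin lies on $\partial B_1(P)$ and inside $B_1(Q)$. Therefore $R=1$ and $M=\{P\}$. The two circles cross on the line $x_1=-\delta/2$, at distance $\sqrt{\delta-\delta^2/4}$ from the axis. It follows that $d\leq\sqrt\delta$ on this line, and that $d=\delta$ on $\partial B_\delta(0)$.

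We use Perron's method in the following form. Let $v$ be a continuous supersolution with $C_P\leq v\leq d$, and let $w$ be the supremum of all 1-subsolutions that vanish outside $\Omega$ and lie below $v$. Then $w$ is a ground state with $w(P)=1$.

Indeed, the competitors are 1-Lipschitz by Lemma \ref{lem:sub}, so $w$ is a 1-subsolution, and $w\geq C_P$. Suppose that $\phi$ touches $w$ from below at $x$ and violates \eqref{eq:super}. Then $w(x)<v(x)$, since $\phi$ would otherwise touch $v$. Replacing $w$ near $x$ by $\max\{w,\phi+\gamma-|\cdot-x|^4\}$, with a small $\gamma>0$, gives a larger competitor. So $w$ is a supersolution, and it is positive by Lemma \ref{lem:super}.

Distance functions are minima of cones. Thus $\dist(\cdot,\Gamma)$, for a closed set $\Gamma$ disjoint from $\Omega$, is a supersolution in any open subset of $\Omega$ where it is at most 1.

\emph{The first ground state.} Let $w_1$ be obtained from $v=d$. We have $w_1(-\delta e_1)\geq C_P(-\delta e_1)=\delta$. Integrating the bound in Lemma \ref{lem:super} (1) along the circle $\partial B_\delta(0)$ gives $w_1\geq e^{-\pi}\delta$ on this circle. On the same circle, $C_Q\leq2\delta$. With $b:=e^{-\pi}/3$, the function
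\[u:=\begin{cases}w_1&\text{in $B_\delta(0)$,}\\ \max\{w_1,\,bC_Q\}&\text{elsewhere,}\end{cases}\]
is therefore a 1-subsolution vanishing outside $\Omega$. It lies below $d$ by \eqref{eq:lip}, so it is a competitor. Hence
\[w_1(Q)\geq b>0.01.\]

\emph{The second ground state.} Let $\Gamma$ consist of the three points $Q+e_1$ and $Q+(-\frac12,\pm\frac{\sqrt3}2)$. Every point of $B_1(Q)$ is within distance 1 of $\Gamma$, so $\psi:=4\sqrt\delta\,\dist(\cdot,\Gamma)$ is a supersolution in $\Omega\cap\{x_1>-\delta/2\}$. Where $|x_1|\leq\delta/2$ we have $\psi>\sqrt\delta$. Thus $\psi>d$ on the line $x_1=-\delta/2$, and $\psi\geq C_P$ to the right of it. Consequently,
\[v:=\begin{cases}d&\text{if $x_1\leq-\delta/2$,}\\ \min\{d,\psi\}&\text{if $x_1>-\delta/2$,}\end{cases}\]
is a continuous supersolution with $C_P\leq v\leq d$. The resulting ground state $w_2$ has
\[w_2(Q)\leq4\sqrt\delta=0.004.\]
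Since $w_1(P)=w_2(P)=1$, part (a) of Theorem \ref{thm:counter} follows.

\subsection{Eigenfunctions without a limit}

We build two chambers that take turns at having the lower $p$-eigenvalue. The point is that this eigenvalue is at most of order $p$ when the largest disc can slide, and at least of order $p^2$ in the following situation.

\begin{lemma}\label{lem:poincare}
Let $0<\eta<1$ and $W_\eta:=B_4(0)\cap\big(B_1(0)\cup\{|x_2|<1-\eta\}\big)$. There is a constant $A_\eta$ such that
\[\int|\phi|^p\dd x\leq\frac{A_\eta}{p^2}\int|\nabla\phi|^p\dd x\qquad\text{for all $p\geq3$ and $\phi\in W_0^{1,p}(W_\eta)$.}\]
\end{lemma}

\begin{proof}
We claim that there is a $\kappa\in(0,1)$ with the following property. For each $x\in W_\eta$, the directions in which the ray from $x$ leaves $W_\eta$ within the distance
\[L(x):=1-\kappa\min\{|x|,1\}\]
include an arc of length at least $\kappa$.

By symmetry, let $x_1,x_2\geq0$. Fix $\beta\in(0,\pi/8)$ with $\cos2\beta>1-\eta$. The points $z=(\sin s,\cos s)$ with $\beta\leq s\leq2\beta$ are outside $W_\eta$, and $\langle x,z\rangle\geq|x|\sin\beta$. If $|x|\leq\sin\beta$, then $|z-x|^2\leq1-|x|\sin\beta$, and the claim holds for such $x$. For the remaining $x\in\overline W_\eta$ it follows by compactness, because $B_1(0)$ is the only unit disc contained in $\overline W_\eta$.

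Let $\phi\in C_c^\infty(W_\eta)$, and let $\omega$ be a direction in the arc. By H\"older's inequality,
\[|\phi(x)|^p\leq\Big(\frac{p-1}{p-2}\Big)^{p-1}L(x)^{p-2}\int_0^{L(x)}|\nabla\phi(x+r\omega)|^p\,r\dd r.\]
The first factor is at most 4. Averaging over the arc gives
\[|\phi(x)|^p\leq\frac4\kappa\,L(x)^{p-2}\int|\nabla\phi|^p\dd x.\]
It remains to note that $\int_{B_4(0)}L^{p-2}\dd x\leq C_\kappa/p^2$.
\end{proof}

We also need Morrey's inequality. There is an absolute constant $C_0\geq1$ such that, in a planar domain with $d\leq1$,
\begin{equation}\label{eq:morrey}
|\phi(x)|\leq C_0\,d(x)^{1/3}\|\nabla\phi\|_p\qquad\text{for $p\geq3$ and $\phi\in W_0^{1,p}$.}
\end{equation}
Fix $\gamma\in(0,1/10)$ so small that $K:=2C_0\gamma^{1/3}$ satisfies $2C_0K\leq1/2$.

Let $\epsilon_0:=1/10$. Given $\eta=\epsilon_{k-1}$, choose $p=p_k\geq2/\eta$ so large that
\begin{equation}\label{eq:choice}
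\frac{p^2}{3A_\eta}\geq\frac{8p}\eta\qquad\text{and}\qquad10\Big(1+\frac{4p}\eta\Big)\leq2^p,
\end{equation}
and put $\epsilon_k:=1/p_k$. Define the stadiums
\[\Sigma_k:=\big\{x\;\big|\;\dist\big(x,[-\epsilon_{k-1},\epsilon_{k-1}]\times\{0\}\big)<1-\epsilon_k\big\},\qquad k\geq1,\]
and the chambers
\[G_+:=B_1(0)\cup\bigcup_{k\text{ even}}\Sigma_k,\qquad G_-:=B_1(0)\cup\bigcup_{k\text{ odd}}\Sigma_k.\]
Our domain is
\[\Omega:=(G_++3e_1)\cup(G_--3e_1)\cup\big((-3,3)\times(-\gamma,\gamma)\big).\]
It is simply connected, it has area less than 10, and $R=1$. Write $\Omega_\pm:=\Omega\cap\{\pm x_1>0\}$.

Let $k$ be even, and write $p=p_k$, $\eta=\epsilon_{k-1}$, and $\lambda=\lambda_p(\Omega)$. Testing \eqref{eq:rayleigh} with the distance to the complement of $\Sigma_k+3e_1$ gives
\begin{equation}\label{eq:upper}
\lambda\leq\frac{|\Sigma_k|\,(p+1)}{4\eta(1-1/p)^{p+1}}\leq\frac{4p}\eta.
\end{equation}
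The stadiums $\Sigma_j$ with $j<k$ lie in the strip $|x_2|<1-\eta$, and those with $j>k$ lie in $B_{1+1/p}(0)$. Hence $\Omega_-+3e_1\subseteq(1+1/p)W_\eta$. Since $(1+1/p)^p<3$, Lemma \ref{lem:poincare}, \eqref{eq:choice}, and \eqref{eq:upper} give
\begin{equation}\label{eq:lower}
\int|\nabla\phi|^p\dd x\geq2\lambda\int|\phi|^p\dd x\qquad\text{for all $\phi\in W_0^{1,p}(\Omega_-)$.}
\end{equation}

Next, $\|\nabla w_p\|_p^p\leq10\lambda\leq2^p$. By \eqref{eq:morrey}, we have $w_p\leq K$ in the neck $N:=\Omega\cap\{|x_1|\leq1\}$, which has area less than 1. Let $\phi$ be equal to $\min\{w_p,K|x_1|\}$ in $N$ and to $w_p$ elsewhere. Its restrictions $\phi_\pm$ to $\Omega_\pm$ belong to $W_0^{1,p}(\Omega_\pm)$, and
\[\int|\nabla\phi|^p\dd x\leq\lambda\int w_p^p\dd x+K^p\leq\lambda\int\phi^p\dd x+(1+\lambda)K^p.\]
We apply the definition of $\lambda$ to $\phi_+$, and \eqref{eq:lower} to $\phi_-$. What remains is
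\[\int|\nabla\phi_-|^p\dd x\leq2(1+\lambda)K^p\leq(2K)^p.\]
So $\phi_-\leq2C_0K\leq1/2$ by \eqref{eq:morrey}. Since also $w_p\leq K\leq1/2$ in $N$, we conclude that
\[w_{p_k}\leq1/2\quad\text{in $\overline\Omega_-$}\qquad\text{when $k$ is even.}\]
The same argument gives $w_{p_k}\leq1/2$ in $\overline\Omega_+$ when $k$ is odd. Every subsequential uniform limit has maximum 1, so no such limit along the even indices can equal one along the odd indices. This proves part (b) of Theorem \ref{thm:counter}.

\end{document}
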